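\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,mathtools,enumitem}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\roman*),font=\normalfont}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\BV}{\mathrm{BV}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
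\newtheorem{remark}[theorem]{Remark}

\title{Strong Szeg\H{o} theorem for $\beta$-ensembles on planar graphs,\\ and anomalous rigidity at junctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ particles with logarithmic repulsion at inverse temperature $\beta>0$, confined to a connected planar graph whose edges are smooth arcs. For $\beta\neq2$, the known fluctuation theorems on planar contours require a smooth curve or arc, and their proofs give no way to move particles through a corner or a junction. We prove the strong Szeg\H{o} theorem for all $\beta>0$ and all $\cC^2$ test functions, on every such graph that has no cusp and bounds its exterior. The limiting mean and variance are explicit. The proof combines a local law, obtained from loop equations, with a change of variables that cuts a short neutral segment out of one edge and inserts it into another.

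We also show that the number of particles on any arc is within $O(\log^2N)$ of its equilibrium value. This order is attained when $\beta\ne2$ and the graph has, for instance, a T-shaped junction, whereas on the circle the right order is $\log N$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}

Let $\Gamma\subset\C$ be a connected finite union of Jordan arcs, each having a regular $\cC^\infty$ parametrization by a closed interval. We call these arcs \textit{edges} and their endpoints \textit{vertices}. We assume that:
\begin{itemize}
\item two edges meet only at common endpoints, and leave such an endpoint in distinct directions;
\item $\Gamma$ is the boundary of the unbounded component $\Omega$ of $\C\setminus\Gamma$.
\end{itemize}
Polygons, trees with nonzero angles and the figure eight are examples. After a dilation, we may and do assume that $\Gamma$ has logarithmic capacity $1$. For $\beta>0$, the \textit{$\beta$-ensemble on $\Gamma$} is the probability measure
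\begin{equation}\label{eq:model}
\diff\P(z_1,\dots,z_N)\coloneqq\frac1{Z_N}\prod_{i<j}|z_i-z_j|^\beta\prod_{i=1}^N|\diff z_i|
\end{equation}
on $\Gamma^N$. At leading order the particles follow the \textit{equilibrium measure} $\mu=\rho(z)|\diff z|$, which minimizes
\[
\cE(\nu)\coloneqq-\iint\log|z-w|\diff\nu(z)\diff\nu(w)
\]
among probability measures on $\Gamma$. Our object of study is the fluctuation measure
\[
L_N\coloneqq\sum_{i=1}^N\delta_{z_i}-N\mu .
\]

On the unit circle with $\beta=2$, the limit of $\E[e^{L_N(f)}]$ is given by Szeg\H{o}'s strong theorem. Johansson extended it to smooth Jordan curves \cite{Joh88}. The case of general $\beta$ was treated much later, for smooth curves in \cite{CJ} and for smooth arcs in \cite{CJV}. To our knowledge, for $\beta\ne2$ the problem has remained open as soon as $\Gamma$ has a corner or a junction.

A vertex is more than a loss of regularity. The flow of a smooth vector field tangent to $\Gamma$ fixes each corner and each junction, so it preserves the number of particles on each branch. The identities obtained from such flows therefore hold whatever the joint law of these numbers. Yet this law affects the linear statistics, and it has to be controlled in some other way.

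\subsection{Main results}

For $w\notin\Gamma$, let $\omega_w$ be the harmonic measure on $\Gamma$ seen from $w$, so that $\omega_\infty=\mu$. The harmonic extension of a function $u$ defined on $\Gamma$ is $u^\Gamma(w)\coloneqq\int u\diff\omega_w$. We write $\diff A$ for the area measure.

\begin{theorem}[Strong Szeg\H{o} theorem]\label{thm:CLT}
For any $\beta>0$ and any real $f\in\cC_c^2(\C)$,
\[
\E\big[e^{L_N(f)}\big]\xrightarrow[N\to\infty]{}\exp\Big(m(f)+\frac{\sigma^2(f)}2\Big),
\]
where
\[
m(f)\coloneqq\Big(\frac1\beta-\frac12\Big)\frac1{2\pi}\int_\C(\log\rho)^\Gamma\,\Delta f\diff A,
\qquad
\sigma^2(f)\coloneqq\frac1{2\pi\beta}\int_{\C\setminus\Gamma}|\nabla f^\Gamma|^2\diff A .
\]
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item It follows that $L_N(f)$ converges to $\mathcal N(m(f),\sigma^2(f))$ in law and in moments. The function $f$ need not vanish near the vertices.
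\item The limit holds along the full sequence, and the fractional parts of the numbers $N\mu(e)$, for $e$ an edge, play no role in it.
\item For $\Gamma=[-2,2]$ one finds $m(f)=(\frac1\beta-\frac12)\big(\int f\diff\mu-\frac{f(2)+f(-2)}2\big)$, in agreement with \cite{CJV}.
\end{itemize}
\end{remark}

The proof uses two concentration estimates. The first concerns the \textit{discrepancy}
\[
H_N\coloneqq\sup\{|L_N(J)|:J\text{ is a subarc of an edge}\}.
\]
For the second, fix an edge $e$ and one of its endpoints. The \textit{mass coordinate} $t(z)\in[0,\mu(e)]$ of $z\in e$ is the $\mu$-measure of the subarc joining this endpoint to $z$. We set
\[
s_N(\zeta)\coloneqq\frac1N\sum_{z_i\in e}\frac1{t(z_i)-\zeta},
\qquad
s(\zeta)\coloneqq\int_0^{\mu(e)}\frac{\diff t}{t-\zeta}.
\]

\begin{theorem}[Rigidity and local law]\label{thm:LL}
Let $\beta>0$ and $q\ge1$.
\begin{enumerate}
\item There is $C>0$ such that, for all $N\ge2$,
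\[
\P(H_N>C\log^2N)\le N^{-q}\qquad\text{and}\qquad\E[H_N^q]^{1/q}\le C\log^2N.
\]
\item For each compact set $K\subset(0,\mu(e))$ there is $C>0$ such that, for all $N\ge2$, $x\in K$ and $0<y\le1$,
\[
\E\big[|s_N(x+\ii y)-s(x+\ii y)|^q\big]^{1/q}\le C\Big(\frac1{Ny}+\frac{\log^2N}N\Big).
\]
\end{enumerate}
\end{theorem}

On the circle, $H_N$ has order $\log N$ \cite{CMN}. The next theorem shows that the second logarithm in Part (i) cannot be removed. If $v$ is an endpoint of $e$, let $a(e,v)\coloneqq\pi/\theta$, where $\theta$ is the largest opening of a sector of $\Omega$ at $v$ adjacent to $e$.

\begin{theorem}[Displacement of particles at a junction]\label{thm:junction}
Let $e_1,\dots,e_k$, with $k\ge3$, be the edges at a vertex $v$, in cyclic order. Let $\theta_j$ be the angle from $e_j$ to $e_{j+1}$ and $a_j\coloneqq a(e_j,v)$. Fix $0<b<1/\max_ia_i$ and a smooth nonincreasing function $\chi$ on $[0,\infty)$, equal to $1$ near $0$ and with sufficiently small support. Set
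\[
f_N(z)\coloneqq\one_{e_j}(z)\big(\chi(|z-v|)-\chi(N^b|z-v|)\big).
\]
Then, with an error of order $\log N$ in $L^1(\P)$,
\[
L_N(f_N)=\Big(\frac1\beta-\frac12\Big)\frac{b^2}{4\pi}
\Big(\frac{a_j-a_{j+1}}{\theta_j}+\frac{a_j-a_{j-1}}{\theta_{j-1}}\Big)\log^2N+O(\log N).
\]
In particular, if $\beta\ne2$ and the $a_i$ are not all equal, then $\P(H_N\ge c\log^2N)\to1$ for some $c>0$.
\end{theorem}

On the stem of a letter T, any $b<1/2$ is allowed and the coefficient of $\log^2N$ is $(\frac1\beta-\frac12)b^2/\pi^2$. This part of the stem thus gains particles when $\beta<2$ and loses particles when $\beta>2$.

Rigidity also determines the free energy up to a power of $\log N$.

\begin{corollary}[Expansion of the free energy]\label{cor:Z}
For any $\beta>0$,
\[
\log Z_N=\log\frac{(\beta N/2)!}{((\beta/2)!)^N}+\frac{\beta N}2\log(2\pi)-\Big(1-\frac\beta2\Big)N\int\log\rho\diff\mu+O(\log^6N),
\]
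where factorials are defined by Euler's Gamma function.
\end{corollary}

We do not determine the true order of this error term, and we do not treat cusps.

\subsection{Connection with the literature}

\paragraph{Coulomb gases on curves.}
For $\beta=2$, the strong Szeg\H{o} theorem on a Jordan curve is due to Johansson \cite{Joh88,Joh22}. Its form for general $\beta$ was predicted by Wiegmann and Zabrodin \cite{WZ} and proved for sufficiently smooth curves by Courteaut and Johansson \cite{CJ}. Johansson and Wolfs \cite{JW} recently added a one-cut external potential. The closest result to Theorem~\ref{thm:CLT} is that of Courteaut, Johansson and Viklund \cite{CJV}, who treat a single $\cC^{19+\alpha}$ arc and $\cC^{4+\alpha}$ test functions. In their smooth settings, these works also identify the constant term of the free energy. The effect of corners on the partition function was computed by Johansson and Viklund \cite{JV}, for $\beta=2$ and particles confined to a Jordan domain.

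\paragraph{Filling fractions.}
On the real line, the central limit theorem goes back to \cite{Joh98}. When the support has several components, the numbers of particles on them produce an additional discrete Gaussian term, which oscillates with $N$ \cite{Shc,BG}. Transport alone then handles only the test functions satisfying finitely many linear constraints \cite{BLS}. We meet constraints of the same kind, one for each edge, and we show that they disappear because the edges touch.

\paragraph{Local laws and discrepancy.}
Bourgade, Mody and Pain \cite{BMP} obtained the optimal local law on the line by applying loop equations to high moments. Dworaczek Guera, Memin and Pain \cite{DMP} adapted this argument to non-analytic potentials, by bounding the remainder in the loop equation with a separate \textit{a priori} estimate. We follow this scheme for Theorem~\ref{thm:LL}(ii). Our \textit{a priori} estimate uses random Lagrange polynomials, as in Ameur's work on planar gases \cite{Ame}, and a version of the classical discrepancy argument for polynomials with simple zeros, see \cite{AB}.

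\subsection{Definitions and strategy}

\paragraph{Potential theory.}
Let $U^\nu(z)\coloneqq\int\log|z-w|\diff\nu(w)$. We use the following classical facts, for which we refer to \cite{ST,GM}. The function $U^\mu$ is the Green function of $\Omega$ with pole at infinity, and it vanishes outside $\Omega$. On neutral measures of finite energy, $\cE^{1/2}$ is a norm. The balayage identity reads
\begin{equation}\label{eq:bal}
U^{\omega_w}(z)=\log|z-w|-U^\mu(w),\qquad z\in\Gamma,\ w\in\C\setminus\Gamma.
\end{equation}
Since $\Gamma$ is connected, Beurling's estimate gives, for $z\in\Gamma$ and $w\notin\Gamma$,
\begin{equation}\label{eq:beurling}
U^\mu(w)\le C\dist(w,\Gamma)^{1/2},\qquad
\omega_w(D(z,r))\le C\Big(\frac r{1\wedge|w-z|}\Big)^{1/2},
\end{equation}
where $w=\infty$ is allowed in the second bound.

Let $d(z)$ be the distance from $z$ to the set of vertices, and let $\partial$ denote differentiation with respect to arclength. Away from the vertices, $\rho$ is smooth and positive, and
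\begin{equation}\label{eq:rho}
\rho(z)\asymp|z-v|^{a(e,v)-1}\ \text{ on $e$ near $v$},\qquad|\partial^k\rho|\le C_k\,\rho\,d^{-k}.
\end{equation}
Indeed, $2\pi\rho$ is the sum of the normal derivatives of $U^\mu$ on the two sides of the edge. In a sector of $\Omega$ of opening $\theta$, the derivative of the exterior conformal map has modulus $\asymp|z-v|^{\pi/\theta-1}$ by \cite[Theorem~3.9]{Pom}. This gives the first estimate. The second follows from the boundary Schauder estimates \cite[Chapter~6]{GT}, applied to $U^\mu$ on each side of the edge in $D(z,cd(z))$. Finally, the absence of cusps implies
\begin{equation}\label{eq:sep}
|z-w|\ge c\,\big(d(z)\vee d(w)\big)\qquad\text{if $z$ and $w$ lie on different edges.}
\end{equation}

\paragraph{Tilted measures.}
For real $g\in\cC_c^2(\C)$, let $\P_g$ be the probability measure proportional to $e^{L_N(g)}\P$. In Sections~\ref{sec:apriori} to~\ref{sec:CLT} we work under $\P_g$, and all estimates are uniform for $g$ in a bounded subset of $\cC^2$. We define
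\begin{equation}\label{eq:Y}
\varphi_N\coloneqq U^{L_N},\qquad
\varphi_*\coloneqq\Big(\frac1\beta-\frac12\Big)\log\rho-\frac g\beta,\qquad
Y_N(\nu)\coloneqq\int_\Gamma(\varphi_N-\varphi_*)\diff\nu .
\end{equation}

\paragraph{Strategy.}
Theorem~\ref{thm:CLT} reduces to showing that $\E_g[Y_N(\nu)]\to0$ for smooth $\nu$ of total mass zero. If $\nu$ has mass zero on every edge, this follows from Johansson's method: we transport $N\mu$ to $N\mu+\nu$ along the edges.

It then suffices to treat, for each pair of adjacent edges $e,e'$, one measure $\lambda$ with mass $1$ on $e$ and mass $-1$ on $e'$. We spread $\lambda$ over $\log N$ scales around the common vertex, so that $\cE(\lambda)=O(1/\log N)$. To transport $N\mu$ to $N\mu+m\lambda$, we remove from the middle of $e'$ a segment of $\mu$-mass $m/N$ containing exactly $m$ particles, and we insert it in the middle of $e$. The local law shows that the cuts cost $o(m)$ in energy. As a change of variables preserves the partition function, we obtain
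\[
m\,Y_N(\lambda)\le\tfrac12m^2\cE(\lambda)+o(m)
\]
with high probability. Choosing $1\ll m\ll\log N$ and then exchanging the two edges gives $Y_N(\lambda)\to0$. This exchange is the main new step. It needs no description of the gas on the microscopic scale at the vertex.

\subsection{Organization of the paper}

The two parts of Theorem~\ref{thm:LL} are proved in Sections~\ref{sec:apriori} and~\ref{sec:LL}. Section~\ref{sec:transport} deals with transport along the edges, and Section~\ref{sec:exchange} with the exchange. We deduce Theorem~\ref{thm:CLT} in Section~\ref{sec:CLT}. Section~\ref{sec:further} contains the proofs of Theorem~\ref{thm:junction} and Corollary~\ref{cor:Z}.

\subsection{Notation}

Constants $c,C>0$ may depend on $\Gamma$, on $\beta$, on a bound for $\|g\|_{\cC^2}$ and on fixed parameters such as $q$ or $\delta$. We always take $N$ large. We write $\|\cdot\|_q$ for the norm of $L^q(\P_g)$ and $\|\cdot\|_\Gamma$ for the supremum norm on $\Gamma$. A function $\nu$ on $\Gamma$ is identified with the measure $\nu(z)|\diff z|$.

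For subarcs $J,J'$ of edges, we set $\|u\|_{\BV(J)}\coloneqq\sup_J|u|+\int_J|\partial u|$ and
\[
\|K\|_{\BV(J\times J')}\coloneqq\sup|K|+\sup_w\int_J|\partial_zK|+\sup_z\int_{J'}|\partial_wK|+\iint_{J\times J'}|\partial_z\partial_wK|.
\]
If $L,L'$ are signed measures whose masses on subarcs are at most $H$ in absolute value, integration by parts gives
\begin{equation}\label{eq:BV}
\Big|\int_Ju\diff L\Big|\le H\|u\|_{\BV(J)},\qquad
\Big|\iint_{J\times J'}K\diff L\diff L'\Big|\le H^2\|K\|_{\BV(J\times J')}.
\end{equation}

\section{A priori bounds}\label{sec:apriori}

We start with three facts about polynomials. First, if $\deg P\le N$, then $|P|\le\|P\|_\Gamma e^{NU^\mu}$ by the maximum principle. Combining this with \eqref{eq:beurling} and Cauchy's formula, we get
\begin{equation}\label{eq:markov}
|P'(z)|\le CN^2\|P\|_\Gamma\ \text{ if }\dist(z,\Gamma)\le N^{-2},
\qquad\text{and hence}\qquad
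\int_\Gamma|P|^\beta|\diff z|\ge cN^{-2}\|P\|_\Gamma^\beta .
\end{equation}
Second, $\|P\|_\Gamma\ge1$ if $P$ is monic, because $\Gamma$ has capacity $1$. Third, for each $n\geq1$ there is a monic polynomial $F_n$ of degree $n$ with $\|F_n\|_\Gamma\le Cn^3$. Indeed, let $\Psi(u)=u+O(1)$ map $\{|u|>1\}$ conformally onto $\Omega$, and take the Faber polynomial
\[
F_n(z)=\frac1{2\pi\ii}\oint_{|u|=1+1/n}\frac{u^n\Psi'(u)}{\Psi(u)-z}\diff u,\qquad z\in\Gamma.
\]
On the contour, $|\Psi'|\le Cn$ by Cauchy's formula and $|\Psi(u)-z|\ge cn^{-2}$ by \eqref{eq:beurling}.

We now introduce
\[
P_i(z)\coloneqq\prod_{j\ne i}(z-z_j),\qquad
\Lambda_N\coloneqq\log N+\max_i\log\frac{\|P_i\|_\Gamma}{|P_i(z_i)|}.
\]
Given the other particles, $z_i$ has density proportional to $|P_i|^\beta e^g$. By \eqref{eq:markov}, this density is at most $CN^2|P_i|^\beta/\|P_i\|_\Gamma^\beta$. A union bound yields
\begin{equation}\label{eq:Lambda}
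\P_g(\Lambda_N>\log N+u)\le CN^3e^{-\beta u},\qquad\text{so that}\qquad\|\Lambda_N\|_q\le C\log N.
\end{equation}

\begin{lemma}[Bound on the potential]\label{lem:pot}
For almost every configuration and all $z\in\C$,
\[
|\varphi_N(z)|\le C\Lambda_N+\sum_{i=1}^N\log_+\frac{N^{-5}}{|z-z_i|}.
\]
\end{lemma}

\begin{proof}
Let $\eta\coloneqq e^{-5\Lambda_N}\le N^{-5}$. It suffices to bound by $C\Lambda_N$ the absolute value of
\[
\widetilde\varphi(z)\coloneqq\sum_i\log\big(|z-z_i|\vee\eta\big)-NU^\mu(z).
\]
This function is continuous on the Riemann sphere and harmonic near infinity.

\textbf{Upper bound.} Comparing leading coefficients in Lagrange's interpolation formula gives $1=\sum_iF_{N-1}(z_i)/P_i(z_i)$. Hence $|P_i(z_i)|\le CN^4$ for some $i$, and $P(z)\coloneqq\prod_j(z-z_j)$ satisfies $\log\|P\|_\Gamma\le C\Lambda_N$. For $z\in\Gamma$, $\widetilde\varphi(z)$ is the mean of $\log|P|$ on the circle $\partial D(z,\eta)$. It is therefore at most $\log\|P\|_\Gamma+CN\eta^{1/2}\le C\Lambda_N$. This bound extends to the sphere, as $\widetilde\varphi$ is subharmonic off $\Gamma$.

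\textbf{Lower bound.} Outside the closed discs $\overline D(z_i,\eta)$, the function $\widetilde\varphi$ is superharmonic, so its minimum is attained on one of them. On $\overline D(z_i,\eta)$, \eqref{eq:markov} gives
\[
|P_i(z)-P_i(z_i)|\le CN^2\eta e^{\Lambda_N}|P_i(z_i)|\le\tfrac12|P_i(z_i)|.
\]
Moreover $|P_i(z_i)|\ge e^{-\Lambda_N}\|P_i\|_\Gamma\ge e^{-\Lambda_N}$. On this disc, we conclude that $\widetilde\varphi\ge\log\eta+\log|P_i|-CN\eta^{1/2}\ge-C\Lambda_N$.
\end{proof}

In particular, if $\nu$ is the sum of a measure with density $O(N^5)$ with respect to area and a measure with density $O(N^3)$ with respect to arclength on $\Gamma$, then
\begin{equation}\label{eq:TV}
\int|\varphi_N|\diff|\nu|\le C\Lambda_N|\nu|(\C)+C/N.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:LL}(i)]
We call \textit{bump} a smooth function $f$ on $\C$, supported in a disc of radius $Cr$ with $r\ge N^{-2}$, whose derivatives of order $k\le2$ are $O(r^{-k})$. Since $L_N(f)=\frac1{2\pi}\int\varphi_N\Delta f\diff A$, the bound \eqref{eq:TV} gives $|L_N(f)|\le C\Lambda_N$ for every bump.

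Let $J$ be a subarc of an edge. Take a smooth partition of unity on $J$, dyadic in the distance to the endpoints of $J$. It writes $\one_J$ as a sum of $O(\log N)$ terms, plus a remainder $0\le f_0\le1$ supported within $CN^{-2}$ of these endpoints. The term at scale $r$ is supported in $\{d\ge cr\}$. By \eqref{eq:sep}, we can extend it to a tubular neighbourhood of width $cr$ that avoids the other edges, so it is the restriction of a bump to $\Gamma$.

The remainder is dominated by a sum $f_*$ of two nonnegative bumps at scale $CN^{-2}$, and $N\mu(f_*)\le C$ by \eqref{eq:beurling}. Thus $|L_N(f_0)|\le|L_N(f_*)|+2N\mu(f_*)\le C\Lambda_N$. We have shown that $H_N\le C\Lambda_N\log N$, and \eqref{eq:Lambda} concludes.
\end{proof}

\section{Loop equations and the local law}\label{sec:LL}

\begin{proof}[Proof of Theorem~\ref{thm:LL}(ii)]
Let $\gamma\colon[0,\mu(e)]\to e$ be the inverse of the mass coordinate. Functions of $t$ are regarded as functions on $\Gamma$ that vanish off $e$. Take a smooth $\chi$ with compact support in $(0,\mu(e))$, with values in $[0,1]$ and equal to $1$ near $K$. For $\zeta=x+\ii y$, set
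\[
u(t)\coloneqq\frac1{t-\zeta},\qquad\psi\coloneqq\chi u,\qquad S\coloneqq\sum_iu(z_i)=Ns_N(\zeta).
\]

\textbf{The loop equation.} For $t$ in the support of $\chi$ and $w\in\Gamma$, let
\[
G(t,w)\coloneqq\partial_t\log|\gamma(t)-w|-\frac{\one_e(w)}{t-t(w)}.
\]
The singularity at $w=\gamma(t)$ is removable, and $2G(t,\gamma(t))=(\log|\gamma'|)'(t)$. The function $G$ is real. As functions of $w$, $G$ and its derivatives in $t$ have bounded $\BV$ norm on each edge. With $t=t(z)$ and $t'=t(w)$, define
\[
k(z,w)\coloneqq\one_{e\times e}(z,w)\frac{\psi(t)-\psi(t')}{t-t'}+\psi(z)G(t,w)+\psi(w)G(t',z).
\]
Let $F$ be a bounded function of the configuration, of class $\cC^1$ in the coordinates $t_i$ of the particles on $e$. Integration by parts in these coordinates gives
\begin{equation}\label{eq:loop}
\E_g\Big[F\Big(\frac\beta2\sum_{i,j}k(z_i,z_j)+\Big(1-\frac\beta2\Big)\sum_ik(z_i,z_i)+\sum_{z_i\in e}\psi(t_i)(g\circ\gamma)'(t_i)\Big)+\sum_{z_i\in e}\psi(t_i)\partial_{t_i}F\Big]=0 .
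\end{equation}
We also have $\iint k\diff\mu\diff\mu=0$, because $\cE$ is stationary at $\mu$ under the flows of the real and imaginary parts of $\psi\,\partial_t$. Since $\sum_{z_i\in e}|t_i-\zeta|^{-2}=\im S/y$, the second and third sums in \eqref{eq:loop} are $O((N+|S|)/y)$.

\textbf{Factorization.} Write $G_x\coloneqq G(x,\cdot)$. The function $\psi-u$ is smooth on $[0,\mu(e)]$, uniformly in $\zeta$, and
\[
\psi(t)G(t,w)=u(t)G_x(w)+\frac{t-x}{t-\zeta}\cdot\frac{\chi(t)G(t,w)-G(x,w)}{t-x}.
\]
The factor $(t-x)/(t-\zeta)$ is bounded by $1$ and has total variation at most $\pi$. Therefore
\[
k=-u\otimes u+u\otimes G_x+G_x\otimes u+Q,
\]
where $Q$ has bounded $\BV$ norm on each edge in either variable, uniformly in the other variable and in $\zeta$. Integrating this identity gives $\iint Q\diff\mu\diff\mu=s^2-2s\mu(G_x)$, with $s=s(\zeta)$. Using \eqref{eq:BV} in one variable at a time, we obtain
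\[
\sum_{i,j}k(z_i,z_j)=-X\widetilde X+O\big((N+|S|)H_N\big),
\qquad X\coloneqq S-Ns,\quad\widetilde X\coloneqq S+Ns-2N\mu(G_x).
\]
Now $\im\widetilde X\ge N\im s\ge cN$ and $|\widetilde X|\ge|S|-CN$. Hence $|\widetilde X|\ge c(N+|S|)\ge c|X|$.

\textbf{Moments.} For an integer $q\ge1$, choose $F=X^{q-1}\overline X^q/\widetilde X$. As $\sum_{z_i\in e}|t_i-\zeta|^{-3}\le|S|/y^2$, the last sum in \eqref{eq:loop} is $O(|X|^{2q-2}/y^2)$. We get
\[
\E_g[|X|^{2q}]\le C\,\E_g\big[|X|^{2q-1}(H_N+y^{-1})\big]+Cy^{-2}\,\E_g[|X|^{2q-2}].
\]
H\"older's inequality gives $\|X\|_{2q}\le C(y^{-1}+\|H_N\|_{2q})$, and Part (i) concludes.
\end{proof}

\begin{corollary}\label{cor:count}
Let $J\subset e$ correspond to an interval of length $\ell/N$ in a fixed compact subset of $(0,\mu(e))$, with $\ell\le\sqrt N$. Then $\|L_N(J)\|_q\le C\log(2+\ell)$.
\end{corollary}

\begin{proof}
Let $f$ be supported in an interval of length $r\le CN^{-1/2}$ near $J$, with $|f^{(k)}|\le Cr^{-k}$ for $k\le2$. Set $\widetilde f(x+\ii y)\coloneqq(f(x)+\ii yf'(x))\vartheta(y/r)$, where $\vartheta$ is a smooth cutoff equal to $1$ near $0$. Then $|\bar\partial\widetilde f|\le C|y|/r^2$, and $\widetilde f$ is supported in a square of side $Cr$. The Helffer--Sj\"ostrand formula
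\[
L_N(f)=\frac N\pi\int\bar\partial\widetilde f\,(s_N-s)\diff A
\]
and Minkowski's inequality give $\|L_N(f)\|_q\le C$. We now decompose $\one_J$ dyadically as in Section~\ref{sec:apriori}, stopping at scale $1/N$. This uses $O(\log(2+\ell))$ functions of the above type.
\end{proof}

\section{Transport along the edges}\label{sec:transport}

\subsection{An exact change of variables}

Let $T$ be a bijection of $\Gamma$, up to finitely many points, which is a diffeomorphism on each arc of a finite partition. It need not be continuous. Assume that $T$ pushes $N\mu$ forward to $N\mu+\nu$, where $|\nu|\le N\rho/2$. We define
\[
K_T(z,w)\coloneqq\log\frac{|Tz-Tw|}{|z-w|},\qquad
\Phi_T\coloneqq\beta(U^\nu\circ T-U^\nu)+\Big(1-\frac\beta2\Big)\log|\partial T|+g\circ T-g,
\]
with $K_T(z,z)\coloneqq\log|\partial T(z)|$.

\begin{lemma}\label{lem:change}
We have $\E_g[e^{W_T}]=1$, where
\begin{equation}\label{eq:W}
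W_T=\beta Y_N(\nu)-\frac\beta2\cE(\nu)+R_T,\qquad
R_T=\frac\beta2\iint K_T\diff L_N\diff L_N+L_N(\Phi_T)+O\Big(\int_\Gamma\frac{\nu^2}{N\rho}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Applying $T$ to every variable in the partition function gives $\E_g[e^{W_T}]=1$ with
\[
W_T\coloneqq\frac\beta2\sum_{i,j}K_T(z_i,z_j)+\sum_i\Big(\Big(1-\frac\beta2\Big)\log|\partial T|+g\circ T-g\Big)(z_i).
\]
We substitute $\sum_i\delta_{z_i}=N\mu+L_N$. Since $U^\mu=0$ on $\Gamma$,
\[
N\int K_T(z,w)\diff\mu(w)=U^\nu(Tz),\qquad N^2\iint K_T\diff\mu\diff\mu=-\cE(\nu).
\]
Moreover, $L_N(U^\nu)=\int\varphi_N\diff\nu$ and $N\mu(g\circ T-g)=\int g\diff\nu$. Finally, $|\partial T|=N\rho/((N\rho+\nu)\circ T)$ and $\nu$ has mass zero, so
\[
N\int\log|\partial T|\diff\mu=\int_\Gamma N\rho\log(N\rho)-\int_\Gamma(N\rho+\nu)\log(N\rho+\nu)
=-\int\log\rho\diff\nu+O\Big(\int_\Gamma\frac{\nu^2}{N\rho}\Big).
\]
The result follows from the definition \eqref{eq:Y} of $Y_N$.
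\end{proof}

\subsection{Sliding maps}

The quantity $n(z)\coloneqq N\rho(z)d(z)$ is the equilibrium number of particles on the edge of $z$ at scale $d(z)$.

\begin{definition}
Let $\delta\in(0,1/2]$. A smooth function $\nu$ on the edges is \textit{$\delta$-admissible} if it is supported in $\{n\ge N^\delta\}$ and $|\partial^k\nu|\le N^{\delta/100}d^{-k-1}$ for $0\le k\le3$.

In the coordinate $x=Nt$ of an edge $e$, the associated \textit{sliding map} $T$ is defined by
\[
T^{-1}(x)=x+\nu([0,x]).
\]
We consider it on the whole of $e$ if $\nu(e)=0$, and only on $\{t\le\frac34\mu(e)\}$ otherwise. It pushes $N\mu$ forward to $N\mu+\nu$ on its range.
\end{definition}

Since $\rho d\le Cd^{1/2}$, an admissible $\nu$ is supported in $\{d\ge N^{-2+\delta}\}$. It follows that
\begin{equation}\label{eq:nu}
\int_\Gamma|\nu|\le CN^{\delta/100}\log N,\qquad
\cE(\nu)\le CN^{\delta/50}\log^3N,\qquad
\int_\Gamma\frac{\nu^2}{N\rho}\le N^{-\delta/2}.
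\end{equation}

\begin{lemma}\label{lem:slide}
Let $\nu$ be $\delta$-admissible, and let $J,J'$ be subarcs of edges, on each of which $T$ is the sliding map or the identity. Then $\|\Phi_T\|_{\BV(J)}\le N^{-2\delta/5}$. Moreover $\|K_T\|_{\BV(J\times J')}\le N^{-2\delta/5}$ in each of the following cases:
\begin{enumerate}
\item $J$ and $J'$ lie on different edges;
\item they lie on the same edge and $T$ is given by the same formula on both;
\item $\dist(J,J')\ge N^{-\delta/50}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau(z)\coloneqq Tz-z$. By \eqref{eq:rho}, $\tau$ is supported in $\{n\ge cN^\delta\}\subset\{d\ge N^{-2}\}$. Near a point $z_0$ of this set, divide arclength by $d(z_0)$ and the coordinate $x$ by $n(z_0)$. By \eqref{eq:rho}, the change between these two coordinates and its inverse have bounded derivatives. In the second coordinate, $T^{-1}$ differs from the identity by $O(N^{-\delta+\delta/100}\log N)$ in $\cC^4$. Hence
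\begin{equation}\label{eq:tau}
|\partial^k\tau|\le N^{-\delta/2}d^{1-k},\qquad0\le k\le3.
\end{equation}

Next, $|\partial^kU^\nu(z)|\le CN^{\delta/100}(\log N)d(z)^{-k}$ for $k=1,2$. To see this, split $\nu$ smoothly at distance $cd(z)$ from $z$. For the far part, use the first bound in \eqref{eq:nu}. For the near part, the kernel is the logarithm of the arclength distance plus a smooth function, and we move the derivatives from this logarithm onto $\nu$. Together with \eqref{eq:tau}, this gives
\[
|\Phi_T|+d\,|\partial\Phi_T|\le CN^{-\delta/2+\delta/100}\log N.
\]
Integration over $\{d\ge N^{-2}\}$ proves the bound on $\Phi_T$.

For the kernel, write $K_T(z,w)=\log\big|1+\frac{\tau(z)-\tau(w)}{z-w}\big|$ and $d_N\coloneqq d\vee N^{-2}$. In cases (i) and (ii),
\[
|\partial_z^i\partial_w^jK_T(z,w)|\le CN^{-\delta/2}d_N(z)^{-i}d_N(w)^{-j},\qquad i,j\in\{0,1\}.
\]
If $|z-w|\ge c(d(z)\vee d(w))$, this follows by differentiating the quotient, which vanishes when $d(z)\vee d(w)<N^{-2}$. Otherwise, by \eqref{eq:sep}, the two points are on the same edge with $d(z)\asymp d(w)$, and it follows from \eqref{eq:tau} and Taylor's formula. Integrating costs a factor $\log^2N$. In case (iii), direct differentiation bounds the same derivatives by $CN^{-\delta/2+3\delta/50}$.
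\end{proof}

\begin{proposition}\label{prop:neutral}
Let $\nu$ be $\delta$-admissible, with $\nu(e)=0$ for every edge $e$. Then
\[
|\E_g[Y_N(\nu)]|\le N^{-\delta/8},\qquad\E_g[|Y_N(\nu)|]\le C(1+\cE(\nu)).
\]
\end{proposition}

\begin{proof}
For $|\alpha|\le1$, let $T$ be the sliding map of $\alpha\nu$ on every edge. By Lemma~\ref{lem:slide}, \eqref{eq:BV}, \eqref{eq:nu} and Theorem~\ref{thm:LL}(i), we have $\E_g[|R_T|]\le N^{-\delta/3}$. Jensen's inequality gives $\E_g[W_T]\le0$, so
\[
\alpha\,\E_g[Y_N(\nu)]\le\tfrac12\alpha^2\cE(\nu)+CN^{-\delta/3}.
\]
The first bound follows with $\alpha=\pm N^{-\delta/6}$. For the second, take $\alpha=\pm1$ and use $\E_g[(W_T)_+]\le\E_g[e^{W_T}]=1$.
\end{proof}

\section{Exchange of particles between two edges}\label{sec:exchange}

Let $e\ne e'$ be edges with a common endpoint $v$. Near $v$, we parametrize both by $r=|z-v|\in(0,r_0)$.

\begin{lemma}\label{lem:energy}
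Let $\vartheta$ be supported in $[N^{-2},r_0)$ with $|\vartheta|\le1$. Let $\nu$ equal $\vartheta(r)\diff r/r$ on $e$ and $-\vartheta(r)\diff r/r$ on $e'$. Then $\cE(\nu)\le C\log N$.
\end{lemma}

\begin{proof}
If $|z-v|=r>r'=|w-v|$, then $\big|\log|z-w|-\log r\big|\le-\log(1-r'/r)$. The kernel $\log(r\vee r')$ integrates to zero against $\nu\otimes\nu$. Thus
\[
\cE(\nu)\le8\int_{N^{-2}}^{r_0}\frac{\diff r}r\int_0^r\log\frac1{1-r'/r}\,\frac{\diff r'}{r'}\le C\log N.\qedhere
\]
\end{proof}

Fix $b_0\in(0,1)$ so small that $n\ge N^{1/2}$ on $\{d\ge N^{-b_0}\}$, and fix a smooth probability density $\vartheta_0$ supported in $(-b_0,-b_0/2)$. Let $\lambda=\lambda_{e,e',v}$ be the measure equal to
\[
\vartheta_0\Big(\frac{\log r}{\log N}\Big)\frac{\diff r}{r\log N}
\]
on $e$, and to the opposite of this on $e'$. Then
\begin{equation}\label{eq:lambda}
\lambda(e)=1,\qquad\lambda(e')=-1,\qquad|\partial^k\lambda|\le\frac{C_k}{d^{k+1}\log N},\qquad\cE(\lambda)\le\frac C{\log N}.
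\end{equation}

\begin{proposition}[Matching of the potentials]\label{prop:exchange}
We have $\E_g[|Y_N(\lambda)|]\le C(\log N)^{-1/4}$.
\end{proposition}

\begin{proof}
On both edges we use the coordinate $x=Nt$ measured from $v$, in which $N\mu$ is the Lebesgue measure. Set
\[
M\coloneqq\lfloor\sqrt{\log N}\rfloor,\qquad\kappa\coloneqq\tfrac1{10},\qquad\varepsilon\coloneqq e^{-M^\kappa}.
\]

\textbf{A good event.} By Corollary~\ref{cor:count}, a unit interval near the middle of either edge contains $O(1)$ particles on average. By averaging over their positions, we can therefore choose deterministic points $p\in e$ and $p'\in e'$, with coordinates within $1$ of $N\mu(e)/2$ and $N\mu(e')/2$, such that the following fails with probability $O(M\varepsilon)$:
\begin{enumerate}[label=(G\arabic*),leftmargin=3em]
\item no particle is within $\varepsilon$ of $p$, or of one of the points $p',p'+1,\dots,p'+M$.
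\end{enumerate}
Let $h$ be the primitive of $L_N$ that vanishes at $p$ on $e$, and at $p'$ on $e'$. Let $\cG$ be the event on which (G1) holds, together with
\begin{enumerate}[label=(G\arabic*),leftmargin=3em,start=2]
\item $H_N\le\log^3N$;
\item $|h(x)|\le(M+|x-p|)^\kappa$ on $e$, and $|h(x)|\le(M+|x-p'|)^\kappa$ on $e'$.
\end{enumerate}
Theorem~\ref{thm:LL}(i) handles (G2), which implies (G3) at distances larger than $\sqrt N/2$. For integers $|j|\le\sqrt N$, Corollary~\ref{cor:count} and Markov's inequality give
\[
\P_g\big(|h(p+j)|>\tfrac13(M+|j|)^\kappa\big)\le C_q(M+|j|)^{-\kappa q/2},
\]
and likewise at $p'$. Between $p+j$ and $p+j+1$ we have $h(p+j)-1\le h\le h(p+j+1)+1$. Summing over $j$ with $q$ large, we obtain $\P_g(\cG^c)\le C(\log N)^{-4}$.

\textbf{A neutral segment.} On $\cG$, the $M+1$ numbers $h(p'+j)$, $0\le j\le M$, are integers bounded by $(2M)^\kappa$. One value is taken at least $cM^{1-\kappa}$ times. Hence there are integers $j\ge0$ and $m$, with $j+m\le M$, such that
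\begin{equation}\label{eq:neutral}
m\ge cM^{1-\kappa},\qquad L_N(I)=0,\qquad\text{where } I=(p_1,p_2)\coloneqq(p'+j,p'+j+m)\subset e'.
\end{equation}

\textbf{The exchange maps.} For every deterministic pair of integers $j\ge0$, $m\ge1$ with $j+m\le M$, define $T=T_{j,m}$ as follows.
\begin{itemize}
\item On $(0,p)\subset e$, it is the sliding map of $m\lambda$, whose range is $(0,p-m)$.
\item On $(0,p_1)\subset e'$, it is the sliding map of $m\lambda$, whose range is $(0,p_2)$.
\item It translates $I\subset e'$ onto $(p-m,p)\subset e$.
\item Elsewhere, it is the identity.
\end{itemize}
The function $m\lambda$ is $\frac12$-admissible, and $T$ is a bijection that pushes $N\mu$ forward to $N\mu+m\lambda$. By Lemma~\ref{lem:change} and a union bound,
\begin{equation}\label{eq:union}
\P_g\Big(\max_{j,m}W_{T_{j,m}}>M^\kappa\Big)\le M^2e^{-M^\kappa}.
\end{equation}
We may thus choose $(j,m)$ after seeing the configuration. We claim that, on $\cG$ and for a pair satisfying \eqref{eq:neutral},
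\begin{equation}\label{eq:claim}
|R_T|\le CM^{3\kappa}.
\end{equation}
The vertices and the \textit{cuts} $p,p_1,p_2$ divide $\Gamma$ into arcs, which we call \textit{pieces}. Those other than $I$ are called \textit{long}.

\textbf{Linear terms.} The last term of $R_T$ in \eqref{eq:W} is $o(1)$ by \eqref{eq:nu}. The long pieces contribute $O(N^{-1/5}H_N)$ to $L_N(\Phi_T)$, by Lemma~\ref{lem:slide}. Both $I$ and $T(I)$ stay at a macroscopic distance from the vertices and from the support of $\lambda$. Hence $|\partial_x\Phi_T|\le CM/N$ on $I$. As $L_N(I)=0$, the contribution of $I$ is $O(M^2H_N/N)$. Thus $L_N(\Phi_T)=o(1)$.

\textbf{Quadratic term away from the cuts.} Let $\vartheta\colon\Gamma\to[0,1]$ be smooth, equal to $1$ within Euclidean distance $2N^{-1/100}$ of $\{p,p'\}$ and to $0$ beyond distance $3N^{-1/100}$. Define
\[
\widetilde h\coloneqq\vartheta h\ \text{ on }e,\qquad
\widetilde h\coloneqq\vartheta\,(h-h(p_1))\ \text{ on }e',\qquad
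L^{(1)}\coloneqq\diff\widetilde h,\qquad L^{(2)}\coloneqq L_N-L^{(1)},
\]
with $\widetilde h=0$ on the other edges. By \eqref{eq:neutral}, $\widetilde h$ vanishes at both ends of every piece. The masses of subarcs under $L^{(1)}$ and $L^{(2)}$ are $O(H_N)$. Moreover, $L^{(2)}$ is carried by $O(1)$ arcs at distance at least $N^{-1/100}$ from the cuts.

Let $J$ be one of these arcs. If $J'$ is a long piece, then Lemma~\ref{lem:slide} applies to $J\times J'$ with $\delta=\frac12$. By \eqref{eq:BV}, the integrals of $K_T$ over $J\times J'$ against $L^{(2)}\otimes L^{(1)}$ and $L^{(2)}\otimes L^{(2)}$ are $O(N^{-1/5}H_N^2)$. For $x\in I$, direct differentiation gives $\|\partial_xK_T(x,\cdot)\|_{\BV(J)}\le CN^{-1+1/50}$. Since $L^{(1)}(I)=0$, the integral over $I\times J$ is $O(MN^{-1+1/50}H_N^2)$. All terms involving $L^{(2)}$ are therefore $o(1)$.

\textbf{Quadratic term near the cuts.} By (G3), at distance $u$ from a cut we have $|\widetilde h|\le C(M+u)^\kappa$. By (G1), we also have $|\widetilde h|\le u$ for $u<\varepsilon$. The second bound removes the boundary terms at the logarithmic singularities of $K_T$, which occur only when both variables tend to a cut. Integrating by parts on each product of pieces, we get
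\[
\iint K_T\diff L^{(1)}\diff L^{(1)}=\iint\widetilde h(x)\widetilde h(y)\,\partial_x\partial_yK_T(x,y)\diff x\diff y .
\]
On the support of $\widetilde h$, the map $T$ is a translation on each piece. Consequently,
\begin{equation}\label{eq:mixed}
\partial_x\partial_yK_T=\frac{\one_{\{Tx,\,Ty\text{ on the same edge}\}}}{(Tx-Ty)^2}-\frac{\one_{\{x,\,y\text{ on the same edge}\}}}{(x-y)^2}+O(N^{-2}).
\end{equation}
The support of $\widetilde h$ has length $O(N^{99/100})$, so the error term contributes $O(N^{-1/50}H_N^2)$. The two main terms cancel when $x$ and $y$ lie in the same piece. There are two other cases in which they do not both vanish. In each, $u$ and $u'$ denote the distances from $x$ and $y$ to a cut bounding their respective pieces.
\begin{itemize}
\item The pieces are the two long pieces of $e$, or those of $e'$. The main terms then have absolute value
\[
\frac1{(u+u')^2}-\frac1{(u+u'+m)^2}\le\frac1{(u+u')^2}\Big(1\wedge\frac{2M}{u+u'}\Big).
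\]
\item One piece is $I$ and the other is long. The pieces are adjacent either before or after applying $T$, and only the corresponding term of \eqref{eq:mixed} is present. Its absolute value is $(u+u')^{-2}$, with $u\le M$.
\end{itemize}
In both cases the region $u+u'<\varepsilon$ contributes $O(1)$. Integrating first at fixed $r=u+u'$, we bound the rest by
\[
C\int_\varepsilon^\infty(M+r)^{2\kappa}\Big(1\wedge\frac Mr\Big)\frac{\diff r}r\le CM^{2\kappa}\log\frac M\varepsilon\le CM^{3\kappa}.
\]
This proves \eqref{eq:claim}.

\textbf{Conclusion.} We combine \eqref{eq:W} with \eqref{eq:lambda}--\eqref{eq:claim}. Outside an event of probability $O((\log N)^{-4})$,
\[
Y_N(\lambda)\le\frac m2\cE(\lambda)+\frac{CM^{3\kappa}}m\le\frac{CM}{\log N}+CM^{4\kappa-1}\le C(\log N)^{-1/4}.
\]
Exchanging $e$ and $e'$ gives the same bound for $-Y_N(\lambda)$. On the exceptional events, $|Y_N(\lambda)|\le C\Lambda_N$ by \eqref{eq:TV} and \eqref{eq:rho}. By \eqref{eq:Lambda} and the Cauchy--Schwarz inequality, they contribute $O(1/\log N)$ to the expectation.
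\end{proof}

\section{Central limit theorem}\label{sec:CLT}

We first remove the constraints $\nu(e)=0$ from Proposition~\ref{prop:neutral}.

\begin{proposition}\label{prop:general}
Let $\nu$ have total mass zero. Assume that $2\nu$ is $\delta$-admissible and that $B\coloneqq\sum_e|\nu(e)|\le\log^2N$. Then
\[
|\E_g[Y_N(\nu)]|\le\frac{C(1+B)}{(\log N)^{1/4}},\qquad
\E_g[|Y_N(\nu)|]\le C\Big(1+B+\cE(\nu)+\frac{B^2}{\log N}\Big).
\]
\end{proposition}

\begin{proof}
Since $\Gamma$ is connected, any two edges are joined by a chain of adjacent edges. We can therefore write $\nu=\nu_0+\sum_\ell c_\ell\lambda_\ell$, where the $\lambda_\ell$ are among the measures $\lambda_{e,e',v}$, $\sum_\ell|c_\ell|\le CB$, and $\nu_0$ has mass zero on every edge. By \eqref{eq:lambda}, $\nu_0$ is $\delta$-admissible and $\cE(\nu_0)\le2\cE(\nu)+CB^2/\log N$. We apply Proposition~\ref{prop:neutral} to $\nu_0$ and Proposition~\ref{prop:exchange} to each $\lambda_\ell$.
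\end{proof}

\begin{lemma}[Mean of the potential]\label{lem:mean}
Let $r\coloneqq N^{-\epsilon}$ with $\epsilon\coloneqq10^{-4}b_0$. Uniformly for $w$ in a bounded set with $\dist(w,\Gamma)\ge r$,
\[
\E_g[\varphi_N(w)]=\varphi_*^\Gamma(w)-\varphi_*^\Gamma(\infty)+o(1).
\]
\end{lemma}

\begin{proof}
Integrating \eqref{eq:bal} against $L_N$ gives $\varphi_N(w)=\int\varphi_N\diff\omega_w$, while $\int\varphi_N\diff\mu=L_N(U^\mu)=0$. So we have to prove that $\E_g[Y_N(\omega_w-\mu)]\to0$.

Multiply $\omega_w$ by a smooth cutoff at scale $r^2$, equal to $0$ on $\{d\le r^2\}$ and to $1$ on $\{d\ge2r^2\}$. Let $\widetilde\omega_w$ be the result, normalized to have mass $1$. By \eqref{eq:beurling}, the mass removed is $O(r^{1/2})$. The same estimate gives
\[
\int_{d\le2r^2}\log\frac1d\diff\omega_w\le Cr^{1/2}\log N,\qquad
\sum_i\int\log_+\frac{N^{-5}}{|z-z_i|}\diff\omega_w(z)\le CN\Big(\frac{N^{-5}}r\Big)^{1/2}.
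\]
With Lemma~\ref{lem:pot} and \eqref{eq:rho}, we deduce $|Y_N(\omega_w-\widetilde\omega_w)|\le Cr^{1/2}\Lambda_N$. The same holds for $\mu=\omega_\infty$ and its truncation $\widetilde\mu$.

The density of $\omega_w$ is given by the normal derivatives of the Green function with pole at $w$. Within distance $r/2$ of $\Gamma$, this Green function is $O(\log N)$. Schauder estimates at scale $cr^2$ yield $|\partial^k\widetilde\omega_w|\le Cr^{-2k-2}\log N$ for $k\le3$, and similarly for $\widetilde\mu$. By the choice of $\epsilon$, the function $2(\widetilde\omega_w-\widetilde\mu)$ is $\frac12$-admissible. Proposition~\ref{prop:general} applies to $\widetilde\omega_w-\widetilde\mu$ with $B\le2$, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CLT}]
Recall that $L_N(f)=\frac1{2\pi}\int\varphi_N\Delta f\diff A$. The set $\{\dist(\cdot,\Gamma)<r\}$ has area $O(r)$, so by \eqref{eq:TV} it contributes $o(1)$ to the expectation of this integral. By \eqref{eq:beurling} and \eqref{eq:rho}, $|\varphi_*^\Gamma|\le C(1+\log_+\frac1d)$, so $\varphi_*^\Gamma$ is locally integrable. Since $\int\Delta f\diff A=0$, Lemma~\ref{lem:mean} gives
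\[
\E_g[L_N(f)]=\frac1{2\pi}\int\varphi_*^\Gamma\Delta f\diff A+o(1)=m(f)-\frac1{2\pi\beta}\int g^\Gamma\Delta f\diff A+o(1).
\]
By the Dirichlet principle, $\nabla f^\Gamma$ and $\nabla(f-f^\Gamma)$ are orthogonal in $L^2(\C)$. Hence $-\int f^\Gamma\Delta f\diff A=\int|\nabla f^\Gamma|^2\diff A$. We take $g=\alpha f$ and use the uniformity in $\alpha\in[0,1]$:
\[
\log\E\big[e^{L_N(f)}\big]=\int_0^1\E_{\alpha f}[L_N(f)]\diff\alpha
\longrightarrow\int_0^1\big(m(f)+\alpha\sigma^2(f)\big)\diff\alpha=m(f)+\frac{\sigma^2(f)}2.\qedhere
\]
\end{proof}

\section{Junctions and the partition function}\label{sec:further}

From now on $g=0$.

\subsection{Displacement of particles at a junction}

\begin{proof}[Proof of Theorem~\ref{thm:junction}]
Use polar coordinates centred at $v$, and let $\chi_N(r)\coloneqq\chi(r)-\chi(N^br)$. Along each edge, the argument is a smooth function of $r\in[0,r_0)$. Let $\Theta$ equal $1$ on $e_j$ and $0$ on the other edges at $v$, and let it be affine in the argument between consecutive edges on each circle. Then $F\coloneqq\chi_N\Theta$ is a Lipschitz extension of $f_N$ with compact support, and $L_N(f_N)=\frac1{2\pi}\int\varphi_N\diff(\Delta F)$.

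Inside the sectors, $\partial_r\Theta$ and $\partial_r^2\Theta$ are bounded. Thus the absolutely continuous part of $\Delta F$ is $O(1/r)$, except on the two annuli carrying $\chi_N'$, where it is $O(1/r^2)$. On both sides of a sector of opening $\theta$ adjacent to $e_j$, the normal derivative of $\Theta$ has modulus $1/(\theta r)+O(1)$. Writing $\nu_i$ for the measure $\chi_N(r)\diff r/r$ on $e_i$, we obtain
\[
\frac{\Delta F}{2\pi}=\nu+\nu',\qquad
\nu\coloneqq\frac1{2\pi}\Big(\frac{\nu_{j+1}-\nu_j}{\theta_j}+\frac{\nu_{j-1}-\nu_j}{\theta_{j-1}}\Big),\qquad|\nu'|(\C)\le C.
\]
As $b<2$, the bound \eqref{eq:TV} applies to $\nu'$, and its contribution is $O(\Lambda_N)$.

The function $2\nu$ is $\delta$-admissible for $\delta=(1-b\max_ia_i)/2$. Its masses on the edges are $O(\log N)$, and $\cE(\nu)=O(\log N)$ by Lemma~\ref{lem:energy}. Proposition~\ref{prop:general} gives $\E[|Y_N(\nu)|]\le C\log N$. Hence, in $L^1(\P)$,
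\[
L_N(f_N)=\Big(\frac1\beta-\frac12\Big)\int\log\rho\diff\nu+O(\log N).
\]
By \eqref{eq:rho}, $\int\log\rho\diff\nu_i=-\frac12(a_i-1)b^2\log^2N+O(\log N)$, which yields the formula.

Finally, $f_N$ is an average of indicator functions of subarcs of $e_j$, so $|L_N(f_N)|\le H_N$. If the $a_i$ are not all equal, choose $j$ such that $a_j$ is maximal and one of $a_{j\pm1}$ is smaller. For $\beta\ne2$, the coefficient of $\log^2N$ is then nonzero.
\end{proof}

\subsection{Expansion of the free energy}

\begin{proof}[Proof of Corollary~\ref{cor:Z}]
As in \cite{CJV}, we parametrize $\Gamma$ by equilibrium mass. Putting the mass coordinates of the edges end to end gives a map $\gamma\colon\R/\mathbb Z\to\Gamma$ that pushes the Lebesgue measure forward to $\mu$ and is smooth outside a finite set of breakpoints. We now regard $L_N$ as a measure on $\R/\mathbb Z$. The kernel
\[
K(t,t')\coloneqq\log\frac{|\gamma(t)-\gamma(t')|}{|e^{2\pi\ii t}-e^{2\pi\ii t'}|},\qquad K(t,t)=-\log\big(2\pi\rho(\gamma(t))\big),
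\]
has mean zero in each variable. In the variables $t_i$, the integrand of $Z_N$ is therefore equal to $\prod_{i<j}|e^{2\pi\ii t_i}-e^{2\pi\ii t_j}|^\beta$ multiplied by
\[
\exp\Big(\frac{\beta N}2\log(2\pi)-\Big(1-\frac\beta2\Big)N\int\log\rho\diff\mu+\mathcal R\Big),
\]
where
\[
\mathcal R\coloneqq\frac\beta2\iint K\diff L_N\diff L_N-\Big(1-\frac\beta2\Big)L_N(\log\rho\circ\gamma).
\]

Let $\widehat d$ be the distance to the breakpoints. Consider the event that $|L_N(J)|\le C\log^2N$ for all intervals $J$ and that $\widehat d(t_i)\ge N^{-D}$ for all $i$. For $C$ and $D$ large, it has probability at least $1/2$ both under $\P$ and under the circular $\beta$-ensemble. This follows from Theorem~\ref{thm:LL}(i) and from the bound $CN^2$ on the density of one particle, both applied to $\Gamma$ and to the unit circle.

By \eqref{eq:rho}, $\widehat d\asymp\rho d$. Using \eqref{eq:sep} away from the diagonal and Taylor's formula near it, as in Lemma~\ref{lem:slide}, we find
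\[
|K(t,t')|\le C\log\frac{1}{\widehat d(t)\widehat d(t')},\qquad
|\partial_t^i\partial_{t'}^jK|\le C\,\widehat d(t)^{-i}\,\widehat d(t')^{-j}
\]
for $i,j\in\{0,1\}$ not both zero. On the above event, \eqref{eq:BV} shows that $\{\widehat d\ge N^{-D}\}$ contributes $O(\log^6N)$ to $\mathcal R$. The complementary set carries no particle, and its contribution is $o(1)$. We integrate over the event and conclude with Dyson's integral
\[
\int_{(\R/\mathbb Z)^N}\prod_{i<j}|e^{2\pi\ii t_i}-e^{2\pi\ii t_j}|^\beta\diff t_1\cdots\diff t_N=\frac{(\beta N/2)!}{((\beta/2)!)^N}.\qedhere
\]
\end{proof}

\end{document}
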